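\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\thalf}{\tfrac12}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The third moment in short intervals and progressions]{The third moment of quadratic Dirichlet $L$-functions in short intervals and arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

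\begin{abstract}
We evaluate the third moment of $L(1/2,\chi_{8d})$ for $d\equiv a\pmod q$ in a smoothed interval of length $H$ near $X$, with error $O(X^{1/2+\varepsilon}(qX/H)^{3/2+\varepsilon})$. This is an asymptotic formula for $qX/H\le X^{1/5-\varepsilon}$. We also give consequences for the unsmoothed moment.
\end{abstract}
\maketitle

\section{Introduction}
The mean value of $L(1/2,\chi_{8d})^3$ is well understood when $d$ runs over a long interval with a fixed smooth weight. Young \cite{Young} evaluated it with error $O(X^{3/4+\varepsilon})$. Diaconu and Whitehead \cite{DW} then isolated a secondary term of size $X^{3/4}$, with error $O(X^{2/3+\varepsilon})$. Young also raised the problem of admitting rougher weights, so as to reach short intervals and the unsmoothed sum. We prove a formula that is uniform in the weight, and at the same time in the modulus of an arithmetic progression. A star on a sum restricts it to positive, odd, squarefree integers.

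\begin{theorem}\label{thm:main}
Let $q\ge1$ be odd and $(a,q)=1$. There are a polynomial $P_{q,a}$ of degree $6$, with coefficients $O(q^{-1+\varepsilon})$, and a constant $b_{q,a}\ll q^{1/4+\varepsilon}$, with the following property. Let $X\ge1$ and $0<H\le X$, and let $F$ be a smooth function supported in $[X/2,3X]$ with
\begin{equation}\label{eq:F}
\int_0^\infty |F^{(j)}(x)|^2dx\ll H^{1-2j},\qquad j=2,3.
\end{equation}
Then
\begin{multline}\label{eq:main}
\sumstar_{d\equiv a\,(q)}L(\thalf,\chi_{8d})^3F(d)=\int_0^\infty F(x)\big(P_{q,a}(\log x)+b_{q,a}x^{-1/4}\big)dx\\
+O\Big(X^{1/2+\varepsilon}\Big(\frac{qX}{H}\Big)^{3/2+\varepsilon}\Big).
\end{multline}
The implied constant depends only on $\varepsilon$ and on the constants in \eqref{eq:F}.
\end{theorem}

The theorems of \cite{Young} and \cite{DW} concern $q=1$ and $H=X$, where our error is $O(X^{1/2+\varepsilon})$. They were preceded by work of Soundararajan \cite{Sound} and of Diaconu, Goldfeld and Hoffstein \cite{DGH}. The polynomial $P=P_{1,1}$ has positive leading coefficient \cite{Sound}, and $b_{1,1}\approx-0.0034$ by \cite{DW}. First and second moments of a twisted family in a fixed progression were studied by Andrade and Smith \cite{AS}.

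Our main concern is the dependence on $q$ and $H$. Put
\[
\mathfrak S(q,a)=\prod_{p\mid q}\frac{\big(1-\leg{2a}{p}p^{-1/2}\big)^{-3}}{(1+3/p)(1-1/p)^{-3}+1/p}.
\]

\begin{cor}\label{cor:short}
Fix $\varepsilon>0$ and a nonzero smooth $\Phi\ge0$ supported in $[0,1]$. As $X\to\infty$, uniformly for $q,a,H$ as above with $qX/H\le X^{1/5-\varepsilon}$,
\[
\sumstar_{d\equiv a\,(q)}L(\thalf,\chi_{8d})^3\,\Phi\Big(\frac{d-X}{H}\Big)\sim\frac{\mathfrak S(q,a)}{\varphi(q)}HP(\log X)\int_0^1\Phi(y)dy.
\]
\end{cor}

For the unsmoothed sum, Young's exponent $3/4$ is exactly the right one in mean square.

\begin{theorem}\label{thm:ms}
Let $\Delta(x)=\sum^*_{d\le x}L(\thalf,\chi_{8d})^3-\int_0^xP(\log y)dy$. For large $X$,
\[
X^{3/2}\ll\frac1X\int_X^{2X}|\Delta(x)|^2dx\ll X^{3/2+\varepsilon}.
\]
\end{theorem}

As noted in \cite{Young}, removing the weight pointwise raises the question of the sign of the central values.

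\begin{theorem}\label{thm:sharp}
Suppose that $L(1/2,\chi_{8d})\ge0$ for all odd squarefree $d>0$. Then, for odd $q\le X^{1/5}$ and $(a,q)=1$,
\[
\sumstar_{\substack{d\le X\\ d\equiv a\,(q)}}L(\thalf,\chi_{8d})^3=\int_0^XP_{q,a}(\log x)dx+O(X^{4/5+\varepsilon}).
\]
\end{theorem}

The hypothesis follows from the Riemann hypothesis for Dirichlet $L$-functions, of which Alp\"oge has recently released a formal proof; see the accounts \cite{Banks,Liu}. Granting that result, Theorem \ref{thm:sharp} is unconditional. No other statement in this paper depends on it. For comparison, \cite[Theorem 1.1]{DGH} states the exponent $0.8533\ldots$ for the unsmoothed sum over all fundamental discriminants.

These results fall short of \cite[Conjecture 1.2]{DGH}, which predicts an error $O(X^{1/2+\varepsilon})$ without smoothing. In particular, we do not isolate the secondary term in the unsmoothed sum.

The method is as follows. We detect the weight and the progression with characters $\psi(d)d^{-it}$, which form a family of size $Q=qX/H$. As in \cite{DGH,DW}, we pass from squarefree $d$ to a multiple Dirichlet series of type $D_4$. We do so by expanding the squarefree local factor in three invariants of the Weyl group action of Chinta and Gunnells \cite{CG,CFG}. Every term of the resulting sieve then has the same functional equations, and the symmetry forces the sieve coefficients to be small. Four functional equations turn the leading term into roughly
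\[
\sum_{d\le Q^4}\frac{L(\thalf,\chi_d)^2}{\sqrt d}\;\overline\psi(d)d^{it}L(\thalf+2it,\psi^2\chi_d).
\]
Two of the three $L$-values are now independent of $(\psi,t)$. We treat them as coefficients, and prove a large sieve inequality for the remaining factor.

Approximate functional equations and mean squares for a double Dirichlet series were studied by Blomer \cite{Blomer}. The proof of our large sieve inequality follows the treatment of Poisson summation in \cite{Sound}. Shortening the smooth sums afterwards by the functional equation is a device that is also central in \cite{Li}.

\section{Tools}
\subsection{Notation}
Throughout, $N$ is a multiple of $8$ and $\cD$ is the set of positive squarefree integers coprime to $N$. Unless otherwise stated, $\psi$ is a character modulo $N$ and $\psi_p$ is its $p$-component. We write $\psi=1$ if $\psi$ is principal. The letters $\mu,\nu$ denote real characters modulo $N$; there are $O(N^\varepsilon)$ of these. For $d\ge1$ we set $\chi_d(n)=\leg dn$ for odd $n$, and $\chi_d(n)=0$ for even $n$. The Mellin transform of $F$ is $\widetilde F$, and $d\sim D$ means $D\le d<2D$.

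We fix a sufficiently small $\eta>0$. In each estimate, all lengths and conductors are bounded by a fixed power of a parameter $Y\ge2$. We write $A\lle B$ for $A\ll_\eta Y^{O(\eta)}B$, with an absolute constant in the exponent. A quantity is \emph{negligible} if it is $O(Y^{-A})$ for every $A$. A \emph{character polynomial of length $C\ge1$} is a function
\[
B(d)=\sum_{c\le C,\ (c,N)=1}\frac{\beta(c)\chi_d(c)}{\sqrt c},\qquad|\beta(c)|\le1.
\]

\subsection{Functional equation}
\begin{lemma}\label{lem:FE}
Let $\chi$ stand either for $\chi_d$ or for $\leg{\cdot}{d}$. For $d\in\cD$,
\[
L(\thalf+s,\psi\chi)=\psi(d)d^{-s}\gamma_N(s,\psi;d)L(\thalf-s,\overline\psi\chi),\qquad\gamma_N(s,\psi;d)=\sum_\mu\gamma(s,\psi,\mu)\mu(d).
\]
The coefficients, which depend on the choice made, are holomorphic for $\re s<1/2$. In any strip $-A\le\re s\le1/4$,
\begin{equation}\label{eq:gamma}
\gamma(s,\psi,\mu)\ll N^\varepsilon\big(N(1+|s|)\big)^{\max(0,-\re s)}.
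\end{equation}
If $p$ is odd and $\psi_p$ has conductor $p^f>1$, then $\gamma(s,\psi,\mu)=0$ unless $\mu_p=\leg{\cdot}{p}^f$.
\end{lemma}
\begin{proof}
Let $\chi=\leg\cdot d$, and let $\psi^*$ modulo $r$ be the primitive character inducing $\psi$. Let $k\in\{0,1\}$ be the parity of $\psi^*\chi$, and let $\epsilon_d=1$ or $i$ according as $d\equiv1$ or $3\pmod4$. The Gauss sum of $\psi^*\chi$ is $\psi(d)\leg rd\tau(\psi^*)\epsilon_d\sqrt d$, so
\[
\gamma_N(s,\psi;d)=\leg rd\frac{\epsilon_d\tau(\psi^*)}{i^k\sqrt r}\Big(\frac r\pi\Big)^{-s}\frac{\Gamma(\frac{1/2-s+k}2)}{\Gamma(\frac{1/2+s+k}2)}\prod_{p\mid N,\,p\nmid r}\frac{1-\psi^*\chi(p)p^{-1/2-s}}{1-\overline{\psi^*}\chi(p)p^{-1/2+s}}.
\]
By reciprocity this depends only on $d$ modulo $8$ and on the symbols $\leg dp$ for odd $p\mid N$. If $p^f\|r$ with $f\ge1$, the dependence on $\leg dp$ is through the factor $\leg dp^f$. Stirling's formula gives \eqref{eq:gamma}. Finally, on odd integers $\chi_d$ is $\leg\cdot d$ or $\leg{-1}{\cdot}\leg\cdot d$, according to $d$ modulo $4$.
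\end{proof}

\subsection{Approximate functional equation}
Fix a smooth $U$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and put
\[
S_M(s,\psi;d)=\sum_n\frac{\psi(n)\chi_d(n)}{n^{1/2+s}}U(n/M).
\]
\begin{lemma}\label{lem:AFE}
Let $d\in\cD$, $1<d\ll D$, $|\re s|\le4\eta$, $N(1+|s|)\ll Q$ and $M=(DQ)^{1/2}Y^\eta$. Up to a negligible error, $L(\thalf+s,\psi\chi_d)$ equals
\[
S_M(s,\psi;d)-\frac{\psi(d)}{2\pi i}\int_{-\eta-iY^\eta}^{-\eta+iY^\eta}d^{-s-v}\gamma_N(s+v,\psi;d)S_M(-s-v,\overline\psi;d)\widetilde U(v)M^vdv.
\]
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{eq:SM}
S_M(s,\psi;d)=\frac1{2\pi i}\int_{(2)}L(\thalf+s+v,\psi\chi_d)\widetilde U(v)M^vdv.
\end{equation}
Move to $\re v=-A$, crossing only the pole at $v=0$, and apply Lemma \ref{lem:FE}. Split the resulting Dirichlet series using $U(n/M)$. By \eqref{eq:gamma}, the tail contributes $O(Y^{O(1)-2\eta A})$. In the other part, return to $\re v=-\eta$ and truncate the integral.
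\end{proof}

\subsection{The quadratic large sieve}
Heath-Brown \cite[Corollary 2 and Theorem 2]{HB} proved the following, where $\chi$ runs over the real primitive characters of conductor at most $K$ and $\re s\in[1/2,1)$ is fixed:
\begin{align}
\sum_\chi\Big|\sum_{n\le M}a_n\chi(n)\Big|^2&\ll(KM)^\varepsilon(K+M)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}|,\label{eq:HB1}\\
\sum_\chi|L(s,\chi)|^4&\ll(K|s|)^{1+\varepsilon}.\label{eq:HB2}
\end{align}
\begin{lemma}\label{lem:mean}
Let $\ell\in\cD$, $|\re s|\le4\eta$ and $N(1+|s|)\lle Q$, and let $B$ be a character polynomial of length $C$. Then
\[
\sum_{k\in\cD,\ k\le K}|L(\thalf+s,\psi\chi_{\ell k})B(k)|^2\lle K+C(\ell KQ)^{1/2}.
\]
\end{lemma}
\begin{proof}
Fix $g=(k,\ell)$. Replacing $\ell k$ by $\ell k/g^2$ changes the $L$-value by Euler factors that are $\lle1$. The term with $\ell k=g^2$ is $\lle CQ^{1/2}$ by convexity. For the others, use Lemma \ref{lem:AFE} and multiply out. This gives sums of length $\lle C(\ell KQ)^{1/2}$ with coefficients $a_n\lle n^{-1/2}$, and \eqref{eq:HB1} applies.
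\end{proof}

\subsection{Poisson summation}
Write $e(x)=\exp(2\pi ix)$, and define
\[
\tau_k(\psi)=\sum_{b\bmod N}\psi(b)e(bk/N),\qquad G_k(m)=\epsilon_m^{-1}\sum_{b\bmod m}\leg bme(bk/m).
\]
Let $(m,N)=1$ and $F\in C_c^\infty(0,\infty)$. Poisson summation and the Chinese remainder theorem give
\begin{equation}\label{eq:poisson}
\sum_{d\ge1}\psi(d)\chi_d(m)F(d)=\frac{\epsilon_m\psi(m)}{Nm}\leg Nm\sum_{k\in\mathbb Z}\tau_k(\psi)G_k(m)\widehat F\Big(\frac k{Nm}\Big).
\end{equation}
Since $|\tau_k(\psi)|$ depends only on $(k,N)$, Parseval's identity gives $|\tau_k(\psi)|^2\le N(k,N)$.

By \cite[Lemma 2.3]{Sound}, $G_k$ is multiplicative and $G_0$ is supported on squares. Moreover:
\begin{itemize}
\item $G_k(p)=\leg kp\sqrt p$;
\item $G_k(p^2)=-p$ if $p\|k$;
\item $G_k(p^j)=0$ if $j\ge v_p(k)+2$.
\end{itemize}

\subsection{The main term}\label{sec:MT}
For $\theta\in\mathbb C^3$, define $E_p,O_p$ by $E_p\pm O_p=\prod_{i=1}^3(1\mp p^{-1/2-\theta_i})^{-1}$. Fix an odd cubefree $l$ and a smooth $\Phi$ supported in $[1/2,3]$. Young \cite[(2.15) and Theorem 3.1]{Young} proved the prediction of \cite{CFKRS} that
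\[
\sumstar_dL(\thalf,\chi_{8d})^3\chi_{8d}(l)\Phi(d/X)=\int_0^\infty\Phi(x/X)P^{(l)}(\log x)dx+O(X^{3/4+\varepsilon}).
\]
Here $P^{(l)}(\log x)$ is the value at $\theta=0$ of the holomorphic function
\begin{equation}\label{eq:CFKRS}
\sum_{\epsilon\in\{\pm1\}^3}A_l(\epsilon_1\theta_1,\epsilon_2\theta_2,\epsilon_3\theta_3)\prod_{\epsilon_i=-1}\Gamma_{\theta_i}x^{-\theta_i}.
\end{equation}
The gamma quotient $\Gamma_\theta$ and the function $A_1(\theta)/\prod_{i\le j}\zeta(1+\theta_i+\theta_j)$ are holomorphic near $0$, and
\[
A_l=A_1\prod_{p\|l}\frac{O_p}{E_p+1/p}\prod_{p^2\|l}\frac{E_p}{E_p+1/p}.
\]
We use this only to identify $P_{q,a}$.

\section{Outline of the method}
Let $p_0$ be a large absolute constant, chosen in Section \ref{sec:local}, and put $N_0=4\prod_{p\le p_0}p$. Let $N_0\mid N$, and let $\nu$ be induced by a real character $\nu^*$ modulo $N_0$. We study
\[
Z_\psi(z)=\sum_{d\in\cD}\frac{\psi(d)L(\thalf,\nu\chi_d)^3}{d^{1/2+z}},\qquad\mathcal M_\psi(F)=\sum_{d\in\cD}\psi(d)L(\thalf,\nu\chi_d)^3F(d).
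\]

\begin{prop}\label{prop:key}
For each $R\ge2$ there are functions $Z_{\psi,R}$, meromorphic for $\re z>0$, with the following properties.
\begin{enumerate}
\item[(i)] $Z_\psi(z)-Z_{\psi,R}(z)\ll_NR^{-\re z}$ uniformly for $\re z\ge2$.
\item[(ii)] The only possible poles are one of order at most $8$ at $z=1/2$, if $\psi^2=1$, and a simple one at $z=1/4$, if $\psi^4=1$. Away from these, $Z_{\psi,R}$ has polynomial growth in vertical strips.
\item[(iii)] For $T\ge1$ and $Y=NRT$,
\[
\sum_{\psi\bmod N}\Big(\int_{-T}^T|Z_{\psi,R}(\eta+it)|^2dt\Big)^{1/2}\lle N^{5/2}T^2.
\]
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem:second}
For $X\le x\le2X$ and $T=X^{1/4}$ we have
\[
\sumstar_{x<d\le x+x/T}L(\thalf,\chi_{8d})^2\ll X^{3/4+\varepsilon}.
\]
\end{lemma}

Lemma \ref{lem:second} is proved in Section \ref{sec:LS}, and Proposition \ref{prop:key} in Section \ref{sec:MDS}. In this section we deduce the results of the introduction from them.

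\subsection{Removing the truncation}
\begin{lemma}\label{lem:psi}
There are functions $m_\psi(x)=P_\psi(\log x)+b_\psi x^{-1/4}$ such that, for $F$ as in Theorem \ref{thm:main} with $X\ge1/N_0$ and $T=X/H$,
\begin{equation}\label{eq:psi}
\sum_\psi\Big|\mathcal M_\psi(F)-\int_0^\infty F(x)m_\psi(x)dx\Big|\ll N^{5/2}X^{1/2}T^{3/2}(NXT)^\varepsilon.
\end{equation}
Here $\deg P_\psi\le7$, and $P_\psi=0$ unless $\psi^2=1$. Also $b_\psi\ll N^{5/4+\varepsilon}$, and $b_\psi=0$ unless $\psi^4=1$.
\end{lemma}
\begin{proof}
Write $\mathcal M_\psi(F)=\frac1{2\pi i}\int_{(2)}Z_\psi(z)\widetilde F(\thalf+z)dz$. If $R\ge4X$ we may replace $Z_\psi$ by $Z_{\psi,R}$: by (i), the difference tends to $0$ as the line moves to the right.

Now move to $\re z=\eta$. By (ii), the residues give $\int Fm_{\psi,R}$, where $m_{\psi,R}$ has the stated shape and vanishing properties. By Plancherel's formula and \eqref{eq:F},
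\[
\int_{\mathbb R}|\widetilde F(\thalf+\eta+it)|^2(1+|t|)^{2j}dt\ll X^{1+2\eta}T^{2j-1},\qquad j=2,3.
\]
Apply Cauchy's inequality and (iii) on dyadic ranges, with $j=2$ for $|t|\le T$ and $j=3$ for $|t|>T$. We obtain
\begin{equation}\label{eq:psiR}
\sum_\psi\Big|\mathcal M_\psi(F)-\int Fm_{\psi,R}\Big|\ll N^{5/2}X^{1/2}T^{3/2}(NRT)^{O(\eta)}.
\end{equation}

Fix nine test functions $\Phi_i$ on $[1,2]$ that are dual to $1,\log y,\dots,(\log y)^7,y^{-1/4}$. Compare \eqref{eq:psiR} for $R$ and $2R$, with $F(x)=\Phi_i(x/X)$ and $X=R/4$. This shows that the coefficients of $m_{\psi,R}-m_{\psi,2R}$ are $O(N^3R^{-1/5})$. Hence $m_{\psi,R}$ tends to a limit $m_\psi$ along powers of $2$, at the same rate. Taking $R\asymp(NXT)^{20}$ gives \eqref{eq:psi}.

Finally, take $F(x)=\Phi_i(x/X)$ with $X=N^5$. Then $\mathcal M_\psi(F)\ll X^{1+\varepsilon}$ by \eqref{eq:HB2}, so \eqref{eq:psi} gives $b_\psi X^{3/4}\ll X^{1+\varepsilon}$.
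\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:short}}\label{sec:deduce}
Take $N=qN_0$. Write $d=md'$ with $m=(d,N)$ and $d'\in\cD$. Then $m$ is one of the $O(1)$ odd divisors of $N_0$ coprime to $q$. With $\nu$ induced by $\chi_{8m}$,
\[
L(\thalf,\chi_{8d})^3=L(\thalf,\nu\chi_{d'})^3\prod_{p\mid N}\big(1-\chi_{8md'}(p)p^{-1/2}\big)^{-3}.
\]
The product is a linear combination of the $\mu(d')$, with coefficients $O(q^\varepsilon)$. Detect $d\equiv a\pmod q$ by characters modulo $q$, and apply Lemma \ref{lem:psi} to $F(mx)$, for each $m$ and $\mu$. This gives \eqref{eq:main}. It also gives $b_{q,a}\ll q^{1/4+\varepsilon}$, since only $O(q^\varepsilon)$ characters satisfy $\psi^4=1$.

Only the real characters modulo $q$ contribute to $P_{q,a}$. These are the $\leg\cdot l$, where $l$ is cubefree and has the same prime factors as $q$. Comparison with Section \ref{sec:MT} gives $\varphi(q)P_{q,a}=\sum_l\leg{2a}lP^{(l)}$. This is \eqref{eq:CFKRS} with $A_l$ replaced by $A_1\mathfrak S_\theta$, where
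\[
\mathfrak S_\theta=\prod_{p\mid q}\frac{E_p+\leg{2a}pO_p}{E_p+1/p},\qquad\mathfrak S_0=\mathfrak S(q,a)=q^{o(1)}.
\]

Recover the value at $\theta=0$ by Cauchy's formula on the circles $|\theta_j|=j\delta$. A small fixed $\delta$ shows that the coefficients of $P_{q,a}$ are $O(q^{-1+\varepsilon})$. Next let $x\ge q$ be large and take $\delta=1/\log x$. On the circles, $A_1\ll(\log x)^6$. Also $\mathfrak S_\theta/\mathfrak S_0=1+O((\log x)^{-1/2})$, because $\sum_{p\mid q}p^{-1/2}\log p\ll(\log2q)^{1/2}$. Therefore
\[
P_{q,a}(\log x)=\frac{\mathfrak S(q,a)}{\varphi(q)}P(\log x)\big(1+O((\log x)^{-1/2})\big).
\]
In particular $P_{q,a}$ has degree $6$, which completes the proof of Theorem \ref{thm:main}.

If $qX/H\le X^{1/5-\varepsilon}$, then both the secondary term and the error term are smaller than $H/q$ by a power of $X$. This proves Corollary \ref{cor:short}.\qed

\subsection{Removing the weight}
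\begin{proof}[Proof of Theorem \ref{thm:ms}]
Let $T=X^{1/4}$. Choose a smooth $0\le V\le1$ that equals $1$ on $[0,1]$, vanishes beyond $1+1/T$, and satisfies $V^{(j)}\ll T^j$. Then $\widetilde V(w)\ll|w|^{-1}(1+|w|/T)^{-A}$. Take $N=N_0$, and let $R\asymp X^{20}$ be a power of $2$. As in the proof of Lemma \ref{lem:psi}, for $x\asymp X$,
\[
\mathcal M_\psi(V(\cdot/x))-\int_0^\infty V(y/x)m_\psi(y)dy=\frac1{2\pi i}\int_{(\eta)}Z_{\psi,R}(z)\widetilde V(\thalf+z)x^{1/2+z}dz+O(1).
\]
By Plancherel's formula and (iii), the right side has mean square $\lle XT^2=X^{3/2}$. Combine these formulas as in Section \ref{sec:deduce}. The resulting main term is $\int_0^xP(\log y)dy+O(X^{3/4+\varepsilon})$.

The smoothed and unsmoothed sums differ by at most $\sum^*_{x<d\le x+x/T}|L(\thalf,\chi_{8d})|^3$. By Cauchy's inequality and Lemma \ref{lem:second}, the square of this is
\[
\ll X^{3/4+\varepsilon}\sumstar_{x<d\le x+x/T}L(\thalf,\chi_{8d})^4.
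\]
By \eqref{eq:HB2}, its average over $x$ is $O(X^{3/2+\varepsilon})$. This proves the upper bound.

For the lower bound, fix a nonzero smooth $\Phi\ge0$ supported in $[1,2]$. Partial summation and Theorem \ref{thm:main} give
\[
-\frac1X\int\Delta(x)\Phi'(x/X)dx=b_{1,1}\widetilde\Phi(\tfrac34)X^{3/4}+O(X^{1/2+\varepsilon}).
\]
Since $b_{1,1}\ne0$ by \cite{DW}, Cauchy's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $T=X^{1/5}/q\ge1$. For each $X'=2^{-j}X\ge1$ with $j\ge1$, choose a smooth minorant and a smooth majorant of the indicator of $(X',2X']$, with transitions of length $H=X'/(4T)$. They satisfy \eqref{eq:F}, and by the hypothesis their sums enclose the unsmoothed one. Their polynomial main terms differ from $\int_{X'}^{2X'}P_{q,a}(\log x)dx$ by $O(X^\varepsilon H/q)$. This quantity, the secondary term $O(q^{1/4+\varepsilon}X^{3/4})$ and the error in \eqref{eq:main} are all $O(X^{4/5+\varepsilon})$. Now sum over $j$.
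\end{proof}

\section{A large sieve inequality}\label{sec:LS}
\subsection{Inner products}
Let $\delta(\psi,s)=1$ if $\psi=1$ and $|s|\le Y^\eta$, and let $\delta(\psi,s)=0$ otherwise.

\begin{lemma}\label{lem:gram}
Fix $\Phi\in C_c^\infty(0,\infty)$. Let $\ell\in\cD$, $D\ge1/2$ and $M\ge1$, and let $B_1,B_2$ be character polynomials of length $C$. Suppose that $\re s_0=0$, and that $|\re s_j|\le2\eta$ and $N(1+|s_j|)\le Q$ for $j=0,1,2$. Then
\begin{multline*}
\sum_{d\ge1}\psi_0(d)d^{-s_0}\Phi(d/D)\prod_{j=1,2}S_M(s_j,\psi_j;\ell d)B_j(d)\\
\lle D\delta(\psi_0,s_0)+CMQ^{1/2}+C(\ell DQ)^{1/2}+CMD^{1/2}\sum_{j=1,2}\delta(\psi_0^2\psi_j^2,s_0+s_j).
\end{multline*}
\end{lemma}
\begin{proof}
Open the four sums, with variables $m_1,m_2\le2M$ and $m_3,m_4\le C$. Apply \eqref{eq:poisson} with $m=m_1m_2m_3m_4$ and $F(x)=x^{-s_0}\Phi(x/D)$.

The term $k=0$ vanishes unless $\psi_0=1$ and $m$ is a square. Since $\widehat F(0)\ll D(1+|s_0|)^{-A}$, it gives the first term of the bound. By partial integration, the terms with $|k|>K:=C^2M^2QY^\eta/D$ are negligible.

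For the remaining terms we use
\[
\widehat F(y)=\frac1{2\pi i}\int_{(1/2)}\widetilde F(1-w)\Gamma(w)\exp(-\tfrac{\pi i}2w\sgn y)(2\pi|y|)^{-w}dw.
\]
The product of the gamma and exponential factors is bounded on this line. Put $w=\thalf-s_0-v$, so that $\widetilde F(1-w)=D^{1/2+v}\widetilde\Phi(\thalf+v)$. We may assume $|v|\le Y^{\eta/2}$. Expand $\epsilon_m\leg Nm$ in real characters. It then suffices to bound, for fixed $v$ and $\mu$,
\begin{equation}\label{eq:ksum}
D^{1/2}\sum_{0<|k|\le K}\frac{(k,N)^{1/2}}{|k|^{1/2}}|\Sigma(k)|,
\end{equation}
where
\[
\Sigma(k)=\sum_{m_1,\dots,m_4}\frac{G_k(m)}{\sqrt m}\,\frac{\psi_0\mu(m)}{m^{1/2+s_0+v}}\,\beta_1(m_3)\beta_2(m_4)\prod_{j=1,2}\frac{\psi_j\chi_\ell(m_j)}{m_j^{s_j}}U(m_j/M).
\]

Write $k=gk_1k_2^2$, where $g$ is a squarefree divisor of $N$ of either sign and $k_1\in\cD$. The weight in \eqref{eq:ksum} is at most $k_1^{-1/2}(k_2,N)/k_2$. The sum of $(k_2,N)/k_2$ over $g$ and $k_2$ is $\lle1$, so we fix $g$ and $k_2$.

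To separate the variables, define a multiplicative function $\varrho_k$ of four integers coprime to $N$ by
\[
\frac{G_k(m)}{\sqrt m}=\sum_{r_jn_j=m_j}\varrho_k(r_1,\dots,r_4)\leg{gk_1}{n_1n_2n_3n_4}.
\]
Consider $\varrho_k(p^{j_1},\dots,p^{j_4})$ with $j=j_1+\dots+j_4$. By M\"obius inversion it is a sum of at most $16$ terms. If $p\nmid k_2$, it is at most $16$ in absolute value, and it vanishes for $j=1$ and for $j>6$. If $p\mid k_2$, it is at most $16p^{j/2}$, and it vanishes for $j>2v_p(k_2)+6$. Thus $|\varrho_k|$ has a majorant $\varrho^+$, independent of $k_1$, with
\[
\sum_{r_j\le Y^{O(1)}}\frac{\varrho^+(r_1,\dots,r_4)}{\sqrt{r_1r_2r_3r_4}}\lle1.
\]

We may therefore fix the $r_j$ as well. The sum over the $n_j$ factors as
\[
\prod_{j=1,2}S_{M/r_j}(s_j',\psi_j';\ell k_1)B_j'(k_1).
\]
Here $s_j'=s_0+s_j+v$, the character $\psi_j'$ is $\psi_0\psi_j$ times a real character, and $B'_j$ is a character polynomial of length $C$. None of these depends on $k_1$.

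In \eqref{eq:SM}, move the contour to real part $\eta$. A pole is crossed only if $k_1=\ell$ and $\psi_j'=1$, and its residue is $\lle M^{1/2}(1+|s_j'|)^{-A}$. Apply Lemma \ref{lem:mean} to the new integral, on dyadic ranges of $k_1$. This gives
\[
\sum_{k_1\le K}\frac{|S_{M/r_j}(s_j',\psi_j';\ell k_1)B_j'(k_1)|^2}{\sqrt{k_1}}\lle K^{1/2}+C(\ell Q)^{1/2}+CM\delta(\psi_0^2\psi_j^2,s_0+s_j).
\]
Since $(DK)^{1/2}\lle CMQ^{1/2}$, the lemma follows from $2|xy|\le|x|^2+|y|^2$.
\end{proof}

\subsection{The inequality}
For a function of $(\psi,t)$, write $\|f\|^2=\sum_\psi\int_{-T}^T|f|^2dt$.

\begin{prop}\label{prop:LS}
Let $T\ge1$, $Q=NT$ and $\ell\in\cD$, and let $\nu$ be any real character modulo $N$. Let $B_{\psi,t}$ be character polynomials of length $C$, depending measurably on $t$. If $b_d$ is supported on the multiples $d\in\cD$ of $\ell$ with $d\sim D$, then
\[
\Big\|\sum_db_d\,\overline\psi(d)d^{it}L(\thalf+2\eta+2it,\psi^2\nu\chi_d)B_{\psi,t}(d)\Big\|^2\lle\Big(\frac D\ell+\ell C^2Q^4\Big)\sum_d|b_d|^2.
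\]
\end{prop}
\begin{proof}
The term $d=1$ contributes $\lle CQ^{3/2}|b_1|^2$ by convexity, so we discard it. The pairs with $\psi^4=1$ and $|t|\le Y^{2\eta}$ form a set of measure $\lle1$. For these, Cauchy's inequality and Lemma \ref{lem:mean} give the acceptable constant $D/\ell+C(DQ)^{1/2}$.

Divide the other pairs into four sets. Two are given by $\pm t>Y^{2\eta}$. For the other two, choose one member from each conjugate pair of non-real characters, and sort according to whether $\psi^2$ was chosen. Any two elements of one set satisfy
\begin{equation}\label{eq:sep}
(\psi\psi')^2\ne1\quad\text{or}\quad|t+t'|>2Y^{2\eta}.
\end{equation}

Insert Lemma \ref{lem:AFE} with $M=(DQ)^{1/2}Y^\eta$, expand $\gamma_N$ in real characters, and write $d=\ell k$. In the dual term, $\overline\psi(d)d^{it}$ becomes $\psi(d)d^{-it}$. There we substitute $(\psi,t)\mapsto(\overline\psi,-t)$, which preserves \eqref{eq:sep}. Each remaining factor is $\lle1$ and depends only on $d$ or only on $(\psi,t)$. It is therefore enough to treat the vectors
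\[
u_{\psi,t}(k)=\overline\psi(k)k^{it}S_M(2it+v,\psi^2\nu;\ell k)B_{\psi,t}(\ell k)
\]
on a set satisfying \eqref{eq:sep}, where $v$ is fixed with $|\re v|\le2\eta$ and $|\im v|\le Y^\eta$.

Let $\Phi\ge0$ majorize the indicator of $[1,2]$. By duality and Schur's test, the constant in the inequality is at most
\[
\sup_{\psi,t}\sum_{\psi'}\int\Big|\sum_{k\ge1}\Phi(\ell k/D)u_{\psi,t}(k)\overline{u_{\psi',t'}(k)}\Big|dt',
\]
with both pairs in the given set. Apply Lemma \ref{lem:gram} with $D/\ell$ in place of $D$, a conductor bound $\lle Q$, and
\begin{gather*}
(\psi_0,s_0)=(\overline\psi\psi',\,it'-it),\qquad(\psi_1,s_1)=(\psi^2\nu,\,2it+v),\\
(\psi_2,s_2)=(\overline{\psi'}^{\,2}\nu,\,-2it'+\overline v).
\end{gather*}
The last term of that lemma vanishes by \eqref{eq:sep}. The first occurs only for a set of $(\psi',t')$ of measure $\lle1$. The constant is thus
\[
\lle\frac D\ell+Q\cdot CD^{1/2}Q\ll\frac D\ell+\ell C^2Q^4.\qedhere
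\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:second}]
Take $N=8$ and $Y=2X$. By Lemma \ref{lem:AFE}, we may replace $L(\thalf,\chi_{8d})^2$ by $|S_M(v,\chi_8;d)|^2$, where $M\lle X^{1/2}$, $|\re v|\le\eta$ and $|\im v|\le Y^\eta$. Majorize the range of summation by a constant multiple of the nonnegative function
\[
\Phi(d/X)\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)(d/x)^{it}dt,
\]
with a suitable $\Phi$. Lemma \ref{lem:gram}, with $\ell=C=1$ and $Q\lle T$, gives the bound $\lle X/T+(XT)^{1/2}\ll X^{3/4}$.
\end{proof}

\section{Calculating with the local factors}\label{sec:local}
\subsection{Three invariant functions}
Let $\alpha_0,\dots,\alpha_3$ be the simple roots of $D_4$, with $\alpha_0$ the central node. Let $W$ be the Weyl group, $\sigma_i$ the simple reflections, and $\rho$ half the sum of the positive roots.

For $\lambda=\sum k_i\alpha_i$, write $x^\lambda=\prod x_i^{k_i}$. The \emph{type} of this monomial is $(k_1+k_2+k_3,k_0)$ modulo $2$. Using sign changes of the variables, every $f\in\mathbb C(u,x)$ splits by type as $f^{00}+f^{10}+f^{01}+f^{11}$.

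The point $\sigma_ix$ is obtained by replacing $x_i$ by $1/x_i$, and each adjacent $x_j$ by $x_ix_j$. Let $f_i^\pm$ be the even and odd parts of $f$ under simultaneous negation of the variables adjacent to $i$. Put
\[
\cT_if=\frac{1-u/x_i}{1-ux_i}f_i^+(\sigma_ix)+\frac1{x_i}f_i^-(\sigma_ix).
\]
By \cite[Lemma 3.2]{CG}, these operators generate a representation $w\mapsto\cT_w$ of $W$. (The variables in \cite{CG} are our $ux_i$, and $q$ there is $u^{-2}$.) Three facts follow directly from the definition.
\begin{itemize}
\item $\cT_i$ commutes with $(u,x)\mapsto(-u,-x)$.
\item $\cT_i$ preserves the space $\mathcal V=\{f:f^{11}=0\}$.
\item The field $\mathbb K$ of functions of type $00$ is stable under $W$, and $\cT_i(hf)=h(\sigma_ix)\cT_if$ for $h\in\mathbb K$.
\end{itemize}

Let $\lambda_0=0$ and
\[
\lambda_1=2\alpha_0+\alpha_1+\alpha_2+\alpha_3,\qquad\lambda_2=3\alpha_0+2(\alpha_1+\alpha_2+\alpha_3).
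\]
All the pairings $\langle\lambda_j,\alpha_i\rangle$ are $0$ or $1$. The monomials $x^{-\lambda_j}$ have types $00$, $10$ and $01$. Following \cite{CG,CFG}, define
\[
g_j=\frac{\sum_{w\in W}\sgn(w)\cT_w(x^{-2\rho-\lambda_j})}{x^{-2\rho}\prod_{\alpha>0}(1-x^{2\alpha})},\qquad\Theta=\prod_{\alpha>0}(1-u^2x^{2\alpha}).
\]
The denominator of $g_j$ is $\sum_w\sgn(w)x^{-2w\rho}$. Hence $g_j$ lies in $\mathcal V$ and is invariant under every $\cT_w$. The next lemma is essentially contained in \cite{CG,CFG}; we give a proof in our normalization.

\begin{lemma}\label{lem:g}
The function $x^{\lambda_j}\Theta g_j$ is a polynomial in $u$ and $x$. All its monomials have even total degree, and it equals $1$ at $u=0$ and at $x=0$.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_j$. Let $I(w)=\{\alpha>0:w^{-1}\alpha<0\}$, and let $\Theta_w$ be the part of the product $\Theta$ indexed by $I(w)$.

The exponents of $x$ occurring in $(1-u^2x_i^2)\cT_ix^\beta$ have the form $\sigma_i\beta+n\alpha_i$ with $|n|\le1$. By induction along a reduced word, $\Theta_w\cT_wx^{-\lambda}$ is a polynomial in $u$ and $x^{\pm1}$, with exponents $-w\lambda+\sum_{\alpha\in I(w)}n_\alpha\alpha$ and $|n_\alpha|\le1$. Now $\rho-w\rho=\sum_{\alpha\in I(w)}\alpha$, and $\lambda-w\lambda$ is a sum of positive roots. Thus
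\[
x^{\lambda+2\rho}\Theta_w\cT_w(x^{-2\rho-\lambda})
\]
is a polynomial, and it vanishes at $x=0$ if $w\ne1$.

It remains to remove the denominators $1-x^{2\alpha}$. The numerator of $g_j$ has the form $f-\cT_if$, where $\Theta f$ is a Laurent polynomial. By the definition of $\cT_i$, this vanishes at $x_i=\pm1$. So $g_j$ has no pole along $x^{2\alpha}=1$ when $\alpha$ is simple. The identity $g_j=\cT_ig_j$ carries this property from $\alpha$ to $\sigma_i\alpha$, and hence to all roots.

The parity statement follows from the symmetry $(u,x)\mapsto(-u,-x)$. At $u=0$, each $\cT_i$ fixes $x^{-\lambda}$, because $\langle\lambda,\alpha_i\rangle\in\{0,1\}$. Hence $g_j=x^{-\lambda}$ there.
\end{proof}

For $f\in\mathcal V$, define a function $[f]$ on $\{0,\pm1\}$ by
\[
[f](\pm1)=(f^{00}\pm f^{10})\prod_{i=1}^3(1\mp ux_i),\qquad[f](0)=\frac{f^{01}}{ux_0}.
\]
Let $g$ be one of the $g_j$. Separating types in $\cT_ig=g$ gives
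\begin{gather}
[g](\chi)\text{ is invariant under }\sigma_1,\sigma_2,\sigma_3\text{ for }\chi\in\{0,\pm1\},\label{eq:invleaf}\\
(1\mp ux_0)(g^{00}\pm g^{01})\text{ is invariant under }\sigma_0,\qquad g^{10}(\sigma_0x)=x_0g^{10}(x).\label{eq:invcentre}
\end{gather}

\subsection{The squarefree local factor}
Let $\cO$ be the ring of quotients of polynomials in $u,x$ whose denominator equals $1$ at $u=0$. Each element of $\cO$ is a power series in $u$ with coefficients in $\mathbb C[x]$. Put
\[
h_0=[g_0],\qquad h_1=x^{\lambda_1}[g_1],\qquad h_2=ux_0x^{\lambda_2}[g_2].
\]
\begin{lemma}\label{lem:local}
For $\chi\in\{0,\pm1\}$,
\begin{equation}\label{eq:h}
h_0(\chi)\in1+u^2x_0\cO,\qquad h_1(\chi)\in\chi+u\cO,\qquad h_2(\chi)\in1-\chi^2+u^2\cO.
\end{equation}
There are $\kappa_0\in1+u^2x_0\cO$, $\kappa_1\in u^3x_0\cO$ and $\kappa_2\in u^4x_0\cO$, independent of $\chi$, such that
\begin{equation}\label{eq:one}
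1=\kappa_0h_0(\chi)+\kappa_1h_1(\chi)+\kappa_2h_2(\chi).
\end{equation}
Moreover, $g_0(x_0,0,0,0)=(1-ux_0)^{-1}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:g}, the components of $x^{\lambda_j}g_j$ of types $00,10,01,11$ lie in
\[
1+u^2\cO,\qquad u\cO,\qquad ux_0\cO,\qquad u^2x_0\cO,
\]
respectively. This gives the claims for $h_1$ and $h_2$. It also gives $h_0(0)\in\cO$ and $h_0(\pm1)\in1+u\cO$.

A polynomial that is invariant under $x_i\mapsto1/x_i$ does not involve $x_i$. We apply this to the coefficients of the powers of $u$. By \eqref{eq:invcentre}, $(1-ux_0)g_0(x_0,0,0,0)$ is independent of $x_0$, so it equals $1$. By \eqref{eq:invleaf}, the restriction of $h_0(\chi)$ to $x_0=0$ is independent of $x_1,x_2,x_3$, so it too equals $1$.

The squarefree local factor is
\[
f=\prod_{i=1}^3(1-ux_i)^{-1}+ux_0.
\]
It satisfies $[f]=1$, and $\cT_if=f$ for $i=1,2,3$. The $x^{-\lambda_j}$ are a basis of $\mathcal V$ over $\mathbb K$. The matrix expressing the $g_j$ in this basis is the identity at $u=0$, so the $g_j$ are a basis as well. Write
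\[
f=c_0g_0+c_1g_1+c_2g_2,\qquad c_j\in\mathbb K.
\]
Then \eqref{eq:one} holds with $c_0=\kappa_0$, $c_1=x^{\lambda_1}\kappa_1$ and $c_2=ux_0x^{\lambda_2}\kappa_2$.

The matrix $(h_j(\chi))$ has determinant $\pm2$ at $u=0$. Solving \eqref{eq:one} therefore shows that $\kappa_j\in\cO$. It also shows that $\kappa_0=1$ at $u=0$, and that $(\kappa_0,\kappa_1,\kappa_2)=(1,0,0)$ at $x_0=0$.

Under $(u,x)\mapsto(-u,-x)$, the functions $f,g_0$ are even, while $g_1,g_2,x^{-\lambda_1}$ are odd. Elements of $\mathbb K$ are unchanged by $x\mapsto-x$. Hence $\kappa_0$ is even in $u$, which proves the claim for $\kappa_0$. For the same reason, the coefficient of $g_2$ in the expansion of $x^{-\lambda_1}$ is even in $u$. It vanishes at $u=0$, so it is $O(u^2)$. Here and in the rest of this proof, $O(u^k)$ refers to formal power series in $u$.

Next we show that $f$ is nearly invariant under $\cT_0$, up to a scalar. Put $y=x_0$ and $\varsigma=\sum_{1\le i\le j\le3}x_ix_j$. Then $f^{00}=1+u^2\varsigma+O(u^4)$, $f^{10}=u(x_1+x_2+x_3)+O(u^3)$ and $f^{01}=uy$. Also
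\[
\cT_0f=\frac{1-u/y}{1-uy}\Big(f^{00}(\sigma_0x)+\frac uy\Big)+\frac1yf^{10}(\sigma_0x).
\]
Expanding, we find
\begin{align*}
(\cT_0f)^{00}&=1+u^2(y^2-y^{-2}+y^2\varsigma)+O(u^4),\\
(\cT_0f)^{01}&=uy\big(1+u^2(y^2-y^{-2}+y^2\varsigma-\varsigma)\big)+O(u^5),\\
(\cT_0f)^{10}&=f^{10}+O(u^3).
\end{align*}
With $\vartheta=(\cT_0f)^{00}/f^{00}=1+O(u^2)$, this reads
\[
\cT_0f=\vartheta f+O(u^3)x^{-\lambda_1}+O(u^5)x^{-\lambda_2},
\]
with coefficients in $\mathbb K$. Comparing the coefficients of $g_1$ and $g_2$ gives
\[
c_1(\sigma_0x)=\vartheta c_1(x)+O(u^3),\qquad c_2(\sigma_0x)=\vartheta c_2(x)+O(u^5).
\]
Both $c_1$ and $c_2$ are exactly invariant under $\sigma_1,\sigma_2,\sigma_3$.

Suppose that $c_1$ has order less than $3$ in $u$, or that $c_2$ has order less than $5$. Its lowest coefficient is then a nonzero $W$-invariant polynomial in $x$, divisible by $x_0$. This is impossible, since $-1\in W$. The claims for $\kappa_1$ and $\kappa_2$ follow. Finally, \eqref{eq:one} now gives the claim for $h_0$.
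\end{proof}

We fix $p_0\ge3$ so large that the denominators of the finitely many elements of $\cO$ in Lemma \ref{lem:local}, and also $\kappa_0$, have modulus at least $1/2$ whenever $|u|\le p_0^{-1/2}$ and $|x_i|\le1$.

\section{Proof of Proposition \ref{prop:key}}\label{sec:MDS}
\subsection{The multiple Dirichlet series}
Let $\xi=(\xi_0;\xi_1,\xi_2,\xi_3)$, where $\xi_i(n)=\psi_i(n)n^{-s_i}$. For $\lambda=\sum k_i\alpha_i$, put $\xi^\lambda=\prod\xi_i^{k_i}$, $\psi^\lambda=\prod\psi_i^{k_i}$ and $s_\lambda=\sum k_is_i$. At a prime $p\nmid N$ we evaluate local functions at $u=p^{-1/2}$ and $x_i=\xi_i(p)$.

Let $c\ell\in\cD$. Set $j(p)=1$ if $p\mid c$, $j(p)=2$ if $p\mid\ell$, and $j(p)=0$ otherwise. When all $\re s_i$ are large, define
\[
\cZ_{c,\ell}(\xi)=\sum_{d,n\in\cD}\leg dn\prod_{p\mid d}g_{j(p)}^{01}\prod_{p\mid n}g_{j(p)}^{10}\prod_{p\nmid Ndn}g_{j(p)}^{00}.
\]
Summing first over $n$ gives
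\begin{equation}\label{eq:dsum}
\cZ_{c,\ell}(\xi)=\sum_{d\in\cD}\frac{\xi_0(d)}{\sqrt d}\prod_{i=1}^3L(\thalf+s_i,\psi_i\chi_d)\prod_{p\nmid N}[g_{j(p)}](\chi_d(p)).
\end{equation}
Summing first over $d$ gives
\begin{multline}\label{eq:nsum}
\cZ_{c,\ell}(\xi)=\sum_{n\in\cD}L\big(\thalf+s_0,\psi_0(\tfrac\cdot n)\big)\prod_{p\mid n}g_{j(p)}^{10}\\
\times\prod_{p\nmid Nn}\big(1-(\tfrac pn)ux_0\big)\big(g_{j(p)}^{00}+(\tfrac pn)g_{j(p)}^{01}\big).
\end{multline}

Let $\sigma_i^\mu\xi$ be obtained by replacing $\xi_i$ by $\xi_i^{-1}$, and each adjacent $\xi_j$ by $\xi_j\xi_i\mu$. Let $\Pi(\xi)=\prod(s_\alpha-\thalf)$, the product being over all roots $\alpha$, positive or negative, for which $\psi^\alpha$ is real. Then $\Pi(\sigma_i^\mu\xi)=\Pi(\xi)$. The following continuation argument is that of \cite{DGH,CG}.

\begin{lemma}\label{lem:cont}
The function $\Pi\cZ_{c,\ell}$ is entire in $(s_0,\dots,s_3)$, and has polynomial growth when the real parts are bounded. For $0\le i\le3$,
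\begin{equation}\label{eq:ZFE}
\cZ_{c,\ell}(\xi)=\sum_\mu\gamma(s_i,\psi_i,\mu)\cZ_{c,\ell}(\sigma_i^\mu\xi).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Omega_i$ be the tube given by $\re s_i>-1/4$ and $\re s_j>A$ for $j\ne i$, where $A$ is large. There $|\Theta|\gg1$.

The polynomial $\Theta([g_0]-1)$ is divisible by $x_0$. So \eqref{eq:dsum} converges absolutely in $\Omega_1,\Omega_2,\Omega_3$. Likewise, the last assertion of Lemma \ref{lem:local} shows that \eqref{eq:nsum} converges absolutely in $\Omega_0$. The only possible pole in $\Omega_i$ is a simple one at $s_i=1/2$, when $\psi_i=1$, and $\Pi$ removes it. The growth is polynomial by convexity.

Lemma \ref{lem:FE}, together with \eqref{eq:invleaf} or \eqref{eq:invcentre}, now gives \eqref{eq:ZFE} term by term when $|\re s_i|<1/4$ and the other real parts are large.

By Bochner's theorem \cite{Bochner}, a function holomorphic on a connected tube extends to the convex hull. The extension takes no new values. Applying this over bounded bases, after dividing by a suitable polynomial, shows that polynomial growth is preserved. So there is a largest convex tube $\Omega\supset\bigcup\Omega_i$ to which $\Pi\cZ_{c,\ell}$ extends with such growth, for all choices of the characters.

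Equation \eqref{eq:ZFE} extends it to the convex tube $\sigma_i\Omega\cap\{\re s_i<1/4\}$. The two definitions agree on the intersection with $\Omega$, which is convex and contains an open set where \eqref{eq:ZFE} is known. By maximality, $\sigma_is\in\Omega$ whenever $s\in\Omega$ and $\re s_i\ge0$. Following reduced words, we see that $\Omega$ contains the $W$-orbit of $(A',A',A',A')$ for every $A'>A$. Hence $\Omega=\mathbb C^4$.
\end{proof}

We normalize by setting
\begin{equation}\label{eq:Ydef}
\cY_{c,\ell}(\xi)=\xi^{\lambda_1}(c)\,\xi^{\lambda_2+\alpha_0}(\ell)\,\ell^{-1/2}\cZ_{c,\ell}(\xi).
\end{equation}
Then
\begin{equation}\label{eq:Y}
\cY_{c,\ell}(\xi)=\sum_{d\in\cD}\frac{\xi_0(d)}{\sqrt d}\prod_{i=1}^3L(\thalf+s_i,\psi_i\chi_d)\prod_{p\nmid N}h_{j(p)}(\chi_d(p)).
\end{equation}
Suppose that $\xi_1=\xi_2$ is a real character and $0\le\re s_3\le2\eta$. By \eqref{eq:h}, \eqref{eq:HB2} and Lemma \ref{lem:mean}, this series converges absolutely for $\re s_0>1/2$. It therefore represents $\cY_{c,\ell}$ there.

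\subsection{The sieve}
Let
\[
\xi(z,v)=\big(\psi(n)n^{-(z-v)};\ \nu,\ \nu,\ \nu(n)n^{-2v}\big).
\]
Evaluating the local functions at $\xi(z,0)$, put
\[
K_0(z)=\prod_{p\nmid N}\kappa_0,\qquad K_1(c)=\prod_{p\mid c}\frac{\kappa_1}{\kappa_0},\qquad K_2(\ell)=\prod_{p\mid\ell}\frac{\kappa_2}{\kappa_0}.
\]
By Lemma \ref{lem:local} these are holomorphic for $\re z>0$. Uniformly for $\re z\ge\eta$,
\begin{equation}\label{eq:K}
K_0(z)\ll_\eta1,\qquad K_1(c)\ll c^{-3/2-\re z+\varepsilon},\qquad K_2(\ell)\ll\ell^{-2-\re z+\varepsilon}.
\end{equation}
Multiply the identities \eqref{eq:one}, with $\chi=\chi_d(p)$, over all $p\nmid N$. For $\re z\ge2$ this gives
\[
Z_\psi(z)=K_0(z)\sum_{c\ell\in\cD}K_1(c)K_2(\ell)\cY_{c,\ell}(\xi(z,0)).
\]
We define $Z_{\psi,R}$ by restricting this sum to $c,\ell\le R$. Part (i) of Proposition \ref{prop:key} follows from \eqref{eq:K}.

At $\xi(z,v)$, the twelve positive roots take the values
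\begin{equation}\label{eq:roots}
s_\alpha=0\ \text{(twice)},\quad2v,\quad z-v\ \text{(four times)},\quad z+v\ \text{(four times)},\quad2z.
\end{equation}
Up to a real character, $\psi^\alpha$ is $\psi$ for the eight roots with values $z\pm v$, and $\psi^2$ for the last root. Part (ii) now follows from Lemma \ref{lem:cont} with $v=0$.

\subsection{Passing to the dual sum}
From now on $z=\eta+it$ with $|t|\le T$. We write $Q=NT$ and $\sigma=\re v$. For real characters $\mu,\nu'$, put
\[
\xi'=\big(\overline\psi\mu(n)n^{-(v-z)};\ \nu',\ \nu',\ \psi^2\nu'(n)n^{-2z}\big).
\]
\begin{lemma}\label{lem:dual}
We have
\[
\cZ_{c,\ell}(\xi(z,0))=\sum_{\mu,\nu'}\frac1{2\pi i}\int_{(1)}\Lambda_{\psi,\mu,\nu'}(z,v)\cZ_{c,\ell}(\xi')dv.
\]
The function $\Lambda$ is independent of $c$ and $\ell$, and is holomorphic for $\sigma>0$. For $2\eta\le\sigma\le1$ it is $O(N^\varepsilon Q^{4\sigma}\exp(-|v|))$. It vanishes unless $\psi_p^2=1$ for every $p>p_0$ with $\nu'_p\ne1$.
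\end{lemma}
\begin{proof}
We omit the subscripts $c,\ell$. Put
\[
\pi_z(v)=(4v^2-\tfrac14)\big((z-v)^2-\tfrac14\big)^4\big((z+v)^2-\tfrac14\big)^4,\qquad\mathcal G(v)=\exp(v^2)\frac{\pi_z(v)}{\pi_z(0)}.
\]
The function $\mathcal G$ is even, and is $O(\exp(-2|v|))$ in vertical strips, uniformly in $t$. By \eqref{eq:roots}, $\mathcal G(v)\cZ(\xi(z,v))$ is entire in $v$.

For $\phi=\sum_\mu\widehat\phi(\mu)\mu$, write $\cZ(\xi;\phi)=\sum_\mu\widehat\phi(\mu)\cZ(\xi_0\mu;\xi_1,\xi_2,\xi_3)$. This amounts to inserting $\phi(d)$ in \eqref{eq:dsum}. The case $i=3$ of \eqref{eq:ZFE} reads
\[
\cZ(\xi(z,-v);\phi)=\cZ\big(\xi(z,v);\phi\,\nu\,\gamma_N(-2v,\nu;\cdot)\big).
\]

To avoid losing a power of $N$ at this step, we restore the missing Euler factors. Let
\[
J_d(s)=\prod_{p\mid N,\ p>p_0}\big(1-\nu^*\chi_d(p)p^{-1/2-s}\big),\qquad\phi_v(d)=\frac{J_d(0)}{J_d(2v)}.
\]
Then $\gamma_N(s,\nu;d)=\gamma_{N_0}(s,\nu^*;d)J_d(s)/J_d(-s)$. Apply Cauchy's theorem to $\cZ(\xi(z,v);\phi_v)\mathcal G(v)/v$ in the strip $|\sigma|\le1/8$, and change $v$ to $-v$ on the left edge. This gives
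\[
\cZ(\xi(z,0))=\frac1{2\pi i}\int_{(1/8)}\cZ\Big(\xi(z,v);\phi_v\cdot\big(1+\nu\gamma_{N_0}(-2v,\nu^*;\cdot)\big)\Big)\mathcal G(v)\frac{dv}v.
\]
The coefficients of the inserted function are holomorphic for $\sigma>0$, and are $O(N^\varepsilon(1+|v|)^2)$ for $0<\sigma\le1$. We move the line to $\sigma=1$.

Now apply \eqref{eq:ZFE} with $i=0,1,2,0$ in turn. With $y=z-v$, the exponents change as follows:
\begin{multline*}
(y;0,0,2v)\to(-y;y,y,y+2v)\to(0;-y,y,y+2v)\\
\to(y;-y,-y,y+2v)\to(-y;0,0,2z).
\end{multline*}
The characters follow the same pattern up to real factors, and the three outer nodes always share one real factor. So we arrive at points $\xi'$. Each of the four factors $\gamma$ is evaluated at $y$, and \eqref{eq:gamma} gives the bound for $\Lambda$.

Finally, let $p>p_0$ and $\psi_p^2\ne1$. Let $\omega$ be the $p$-component of the central character before the four steps, so that $\omega^2\ne1$. Let $p^f$ be its conductor and put $\tau=\leg\cdot p^f$. Then $\omega\tau$ also has conductor $p^f$. By the last assertion of Lemma \ref{lem:FE}, the $p$-components must be
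\begin{multline*}
(\omega;1,1,1)\to(\overline\omega;\omega\tau,\omega\tau,\omega\tau)\to(1;\overline\omega\tau,\omega\tau,\omega\tau)\\
\to(\omega;\overline\omega\tau,\overline\omega\tau,\omega\tau)\to(\overline\omega;1,1,\omega^2).
\end{multline*}
Thus $\nu'_p=1$.
\end{proof}

\subsection{Completion of the proof}
Insert Lemma \ref{lem:dual} into the definition of $Z_{\psi,R}$. Fix one of the $O(N^\varepsilon)$ pairs $\mu,\nu'$, and call its contribution $Z'$. Let $m$ be the product of the primes $p>p_0$ with $\nu'_p\ne1$. By the lemma, $Z'$ vanishes for all but $O(N^{1+\varepsilon}/m)$ characters $\psi$. By Cauchy's inequality in $\psi$, part (iii) will follow from
\begin{equation}\label{eq:goal}
\|Z'\|\lle m^{1/2}Q^2.
\end{equation}

We convert $\cZ_{c,\ell}(\xi')$ to $\cY_{c,\ell}(\xi')$. The two monomials in \eqref{eq:Ydef} have modulus at most $1$ at $\xi(z,0)$. At $\xi'$ they have moduli $c^{-2\sigma}$ and $\ell^{-4\sigma}$. Expand by \eqref{eq:Y}, and split into dyadic ranges $c\sim C$, $\ell\sim E$, $d\sim D$. Then
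\[
Z'=K_0(z)\sum_{C,E,D}\frac1{2\pi i}\int_{(1)}\Lambda(z,v)\,I\,dv,
\]
where
\begin{multline*}
I=\sum_{\substack{c\sim C,\ \ell\sim E\\c\ell\in\cD}}w_1(c)w_2(\ell)\sum_{\substack{d\sim D\\d\in\cD}}\frac{\overline\psi\mu(d)}{d^{1/2+v-z}}L(\thalf,\nu'\chi_d)^2\\
\times L(\thalf+2z,\psi^2\nu'\chi_d)\prod_{p\nmid N}h_{j(p)}(\chi_d(p)).
\end{multline*}
The weights depend on $\psi,t,v$, and vanish beyond $R$. By \eqref{eq:K}, $w_1(c)\lle C^{2\sigma-3/2}$ and $w_2(\ell)\lle E^{4\sigma-2}$. Each $I$ is holomorphic for $\sigma>\eta$, so in each term we may choose any $\sigma\in[2\eta,1]$. We claim that, with $Y=NRTD$,
\begin{equation}\label{eq:I}
\|I\|\lle m^{1/2}C^{2\sigma-1}E^{4\sigma-2}D^{-\sigma}\big(D^{1/2}+CEQ^2\big).
\end{equation}

At $\xi'$ we have $|x_i|\le1$ and $|x_0|\le p^{-\eta}$. So \eqref{eq:h} gives
\[
h_0=1+O(p^{-1-\eta}),\qquad h_1=\chi_d(p)+O(p^{-1/2}),\qquad h_2=1_{p\mid d}+O(p^{-1}).
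\]
Write each remainder as a combination of the three indicators $1_{\chi_d(p)=\epsilon}$, with $\epsilon\in\{0,\pm1\}$, and multiply out.

A term of this expansion is specified by the products $f_0,f_1,f_2$ of the primes at which a remainder of $h_0,h_1,h_2$ is taken, together with a value of $\epsilon$ at each of these primes. Put $c=f_1c'$ and $\ell=f_2\ell'$, so that $f_0,f_1,f_2,c',\ell'$ are pairwise coprime. The term is the product of three factors:
\begin{itemize}
\item the function $\chi_d(c')1_{\ell'\mid d}$;
\item an indicator function of $d$ that does not depend on $\psi,t,c',\ell'$;
\item a coefficient that does not depend on $d,c',\ell'$.
\end{itemize}
The coefficient, multiplied by the number of choices of the $\epsilon$'s, is $\lle f_0^{-1-\eta/2}f_1^{-1/2}f_2^{-1}$, uniformly in $\psi$ and $t$.

Fix such a term, and fix $\ell'\sim E'=E/f_2$. The sum over $c'$ is a character polynomial of length $2C$, multiplied by a constant $\lle C^{2\sigma-1}f_1^{-1/2}$. Apart from this constant, Proposition \ref{prop:LS} bounds the norm of the sum over $c'$ and $d$ by
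\begin{equation}\label{eq:afterLS}
\lle\Big(\frac D{E'}+E'C^2Q^4\Big)^{1/2}D^{-1/2-\sigma}\Big(\sum_{d\in\cD,\ d\sim D,\ \ell'\mid d}|L(\thalf,\nu'\chi_d)|^4\Big)^{1/2}.
\end{equation}

The characters $\nu'\chi_d$ are induced by distinct real primitive characters of conductor $O(mD)$. By \eqref{eq:HB2} and the divisor bound, the last sum, summed over $\ell'$, is $\lle mD$. By Cauchy's inequality, the sum of \eqref{eq:afterLS} over $\ell'$ is therefore
\[
\lle m^{1/2}D^{-\sigma}\big(D^{1/2}+CEQ^2\big).
\]
The remaining sum of $f_0^{-1-\eta/2}f_1^{-1}f_2^{-1}$, over all $f_0$ and over $f_1,f_2\le R$, is $\lle1$. This proves \eqref{eq:I}.

Put $D_0=C^2E^4Q^4$. By \eqref{eq:I} and the bound for $\Lambda$, the triple $(C,E,D)$ contributes to $\|Z'\|$ an amount
\[
\ll(NRTD)^{O(\eta)}m^{1/2}Q^2\Big(\frac{D_0}D\Big)^\sigma\Big(1+\frac D{D_0}\Big)^{1/2}.
\]
Take $\sigma=2\eta$ if $D\le D_0$, and $\sigma=1$ otherwise. Summing over dyadic $D$, and over dyadic $C,E\le R$, gives \eqref{eq:goal}. This proves Proposition \ref{prop:key}.\qed

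\begin{thebibliography}{CFKRS}
\bibitem[AS]{AS} J. C. Andrade and K. Smith, \emph{On the moments of certain families of Dirichlet $L$-functions}, arXiv:2201.11471.
\bibitem[Ba]{Banks} W. D. Banks, \emph{The Alp\"oge--Claude proof of the Riemann hypothesis}, arXiv:2612.09198.
\bibitem[Bl]{Blomer} V. Blomer, \emph{Subconvexity for a double Dirichlet series}, Compositio Math. 147 (2011), 355--374.
\bibitem[Bo]{Bochner} S. Bochner, \emph{A theorem on analytic continuation of functions in several variables}, Ann. of Math. 39 (1938), 14--19.
\bibitem[CFG]{CFG} G. Chinta, S. Friedberg and P. E. Gunnells, \emph{On the $p$-parts of quadratic Weyl group multiple Dirichlet series}, J. Reine Angew. Math. 623 (2008), 1--23.
\bibitem[CG]{CG} G. Chinta and P. E. Gunnells, \emph{Weyl group multiple Dirichlet series constructed from quadratic characters}, Invent. Math. 167 (2007), 327--353.
\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005), 33--104.
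\bibitem[DGH]{DGH} A. Diaconu, D. Goldfeld and J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. 139 (2003), 297--360.
\bibitem[DW]{DW} A. Diaconu and I. Whitehead, \emph{On the third moment of $L(\frac12,\chi_d)$ II: the number field case}, J. Eur. Math. Soc. 23 (2021), 2051--2070.
\bibitem[H-B]{HB} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995), 235--275.
\bibitem[Li]{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024), 697--733.
\bibitem[Liu]{Liu} B. Liu, \emph{On a complete written proof of the generalized Riemann hypothesis for Dirichlet $L$-functions}, arXiv:2611.38136.
\bibitem[So]{Sound} K. Soundararajan, \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. 152 (2000), 447--488.
\bibitem[Y]{Young} M. P. Young, \emph{The third moment of quadratic Dirichlet $L$-functions}, Selecta Math. 19 (2013), 509--543; arXiv:1203.4457.
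\end{thebibliography}
\end{document}
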